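# Discrete torsion and the cohomology of desingularizations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Orbifold string theory attaches Hodge numbers to a singular Calabi–Yau space and predicts that they reappear in classical geometry. Without discrete torsion they are the Hodge numbers of a crepant resolution. This is the McKay correspondence, known in every dimension through the work of Batyrev, Denef–Loeser and Yasuda (see [Y]).

Discrete torsion changes the answer. Vafa and Witten [VW] found that it turns the numbers $(h^{1,1},h^{2,1})=(51,3)$ of $T^6/(\mathbb Z_2\times\mathbb Z_2)$ into $(3,51)$. They argued that the new numbers belong to a *deformation* of the orbifold with 64 nodes; see also [AMG], [KKSS]. Ruan [R] defined twisted orbifold cohomology for arbitrary orbifolds. He conjectured that it computes the cohomology of desingularizations, up to a contribution from small resolutions.

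One must first say which deformations belong to a given discrete torsion $\alpha$. We follow Douglas [D], Berenstein–Leigh [BeL] and Căldăraru–Giaquinto–Witherspoon [CGW]: they are those along which the $\alpha$-twisted crossed product algebra deforms. We call them $\alpha$-deformations (Definition 2.3).

Two difficulties arise beyond dimension three. As pointed out in [CGW], Hochschild homology sees only the sums $\sum_{p-q=j}h^{p,q}$. Moreover, the comparison of the deformed algebra with a commutative resolution, available locally for threefolds [IW], is conjectural in general even for Euler characteristics [V, Conjecture 5.3]. We overcome both difficulties and prove the Vafa–Witten prediction in the following form.

**Theorem 1.1:** *Let $X$ be a projective Calabi–Yau orbifold of any dimension, $\alpha$ a discrete torsion, and $X_t$ a very general fiber of an $\alpha$-deformation. Suppose that one of the following holds.*

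*(a) $X_t$ has at worst conifold singularities.*

*(b) $X_t$ has small resolutions étale locally, and $(X,\alpha)$ satisfies the hard Lefschetz condition.*

*Then for all $p,q$,*
$$\dim IH^{p,q}(X_t)=\dim H^{p,q}_{orb}(X,\mathcal L_\alpha).\tag{1.1}$$
*In particular, any small resolution of $X_t$, projective or not, has the twisted orbifold Hodge numbers of $X$.*

Here a conifold singularity is étale locally the product of a three-dimensional node and a smooth variety. A resolution is small if, for each $i\ge1$, the points with fibers of dimension $\ge i$ have codimension $>2i$.

The local groups may be nonabelian, $X$ need not be a global quotient, and no correction term from the small resolution appears. The hard Lefschetz condition (Definition 2.1) holds, for example, when the local groups are orthogonal or symplectic. In case (a) we obtain it as a consequence. We do not know whether it can be dropped in (b). We do not claim Ruan's conjecture in its literal form, which quantifies over all desingularizations, and we do not treat resolutions with exceptional divisors.

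The proof is an induction on hypersurface sections. It reduces the two difficulties to finitely many points. Some twisted sectors at points of $X$ may have degree shifting numbers $\iota\ne n/2$, where $n=\dim X$. The deformed algebra may have $N$ classes at points of $X_t$ which intersection cohomology does not see. Modular invariance of discrete torsion ties these together:
$$\sum\left(\iota-\frac n2\right)^2=\frac{n}{12}\,N.\tag{1.2}$$
So if either defect vanishes, both do.

Behind (1.2) is the Libgober–Wood identity [LW]. Its stringy version is due to Batyrev [Ba2], and our derivation adapts the elliptic genera of Borisov–Libgober [BL] and Libgober–Szczesny [LS]. Abuaf [Ab] uses the signature in a related way to supplement Hochschild homology. Our use of correspondences follows [CG] and [CH]. For birational, rather than deformation, comparisons with a twist, see [BP] and [GS]. The untwisted local symplectic prototype of (1.1) is the computation of the cohomology of Calogero–Moser spaces in [EG].

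Section 2 introduces $\alpha$-deformations. Section 3 compares Hochschild homology with intersection cohomology, and Section 4 proves the Libgober–Wood identities. Theorem 1.1 is proved in Section 5, and examples are computed in Section 6.

## 2. Twisted orbifold cohomology and deformations

### 2.1 Review of twisted orbifold cohomology

An orbifold is a connected smooth proper Deligne–Mumford stack $\mathcal X$ over $\mathbb C$ with trivial generic stabilizer and projective coarse space $\pi:\mathcal X\to X$. Put $n=\dim X\ge1$. Let $\mathcal O(1)$ be very ample on $X$, with first Chern class $H$. For the sake of the induction we assume only
$$\omega_{\mathcal X}\cong\pi^*\mathcal O(k)\quad\text{for some integer }k.\tag{2.1}$$
The Calabi–Yau case is $k=0$. By (2.1), the local groups lie in $SL(n,\mathbb C)$, $X$ is Gorenstein, and $\pi$ is an isomorphism in codimension one.

By a discrete torsion we mean a class $\alpha\in H^2(\mathcal X,\mu_r)$. Every element of finite order in $H^2(\pi_1^{orb}(X),U(1))$ gives one. The class $\alpha$ defines a central extension of each local group. For commuting elements $g,h$, let $\gamma(g,h)$ be the commutator of their lifts. This phase is alternating and bimultiplicative on abelian subgroups.

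The characters $\gamma(g,\cdot)$ define flat line bundles $L_{(g)}$ of finite order on the sectors $X_{(g)}$, the components of the inertia stack. They form the inner local system $\mathcal L_\alpha$ of [R]. If $g$ has eigenvalues $e^{2\pi ia_j}$ with $0\le a_j<1$, put $\iota_{(g)}=\sum a_j\in\mathbb Z$. Then
$$H^{p,q}_{orb}(X,\mathcal L_\alpha)=\bigoplus_{(g)}H^{p-\iota_{(g)},\,q-\iota_{(g)}}(X_{(g)},L_{(g)}).$$

**Definition 2.1:** *A sector is* regular *if its generic local group acts trivially on $L_{(g)}$. It is* balanced *if $\iota_{(g)}=\iota_{(g^{-1})}$, that is, if $2\iota_{(g)}=n-\dim X_{(g)}$. The pair $(X,\alpha)$ satisfies the* hard Lefschetz condition *if all regular sectors are balanced.*

Only regular sectors contribute to the cohomology. A general hypersurface section $D\subset X$ is again an orbifold satisfying (2.1) when $n\ge2$. Its sectors are the components of the hypersurface sections of the sectors of $X$, with the same degree shifting numbers and generic local groups.

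**Lemma 2.2:** *Consider the contribution of the balanced sectors to $H^*_{orb}(X,\mathcal L_\alpha)$, or the intersection cohomology of an $n$-dimensional projective variety. In either case $H$ satisfies the hard Lefschetz theorem centered at degree $n$. Restriction to a general hypersurface section is an isomorphism in degrees $\le n-2$. Both statements respect Hodge types.*

**Proof:** These are the Lefschetz theorems for pure Hodge modules [S]. For a balanced sector, the shift by $2\iota_{(g)}$ moves its middle degree to $n$. $\Box$

### 2.2 Deformations attached to a discrete torsion

Let $\mathcal E$ be an $\alpha$-twisted vector bundle on $\mathcal X$ whose fiber at each point contains every irreducible $\alpha$-projective representation of the local group. Put $\mathcal A_0=\pi_*\mathcal End(\mathcal E)$. Modules over $\mathcal A_0$ are equivalent to $\alpha$-twisted sheaves on $\mathcal X$. For a global quotient $M/G$ and $\alpha\in H^2(G,U(1))$, the choice $\mathcal E=\mathcal O_M\otimes\mathbb C_\alpha[G]$ gives the twisted crossed product of [CGW].

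**Definition 2.3:** *An $\alpha$-deformation of $X$ over a smooth pointed curve $(C,0)$ consists of a flat family $\mathfrak X\subset\mathbb P^l\times C$ with fiber $X$ at $0$, and a coherent $\mathcal O_{\mathfrak X}$-algebra $\mathcal A$, flat over $C$, whose fiber at $0$ is an algebra $\mathcal A_0$ as above.*

Fix a countable algebraically closed field $k_0\subset\mathbb C$ over which these data are defined. Very general means $t\notin C(k_0)$, so we may shrink $C$ over $k_0$ freely. From now on write
$$Z=X_t,\qquad \mathcal B=\mathcal A|_{X_t}.$$
A general hypersurface in $\mathbb P^l$ cuts out an $\alpha$-deformation of $D$, with fiber $D_t\subset Z$. We always take the hypersurface to be defined over $k_0$. Such hypersurfaces are Zariski dense, so they can be chosen general with respect to both $X$ and $Z$, and $t$ remains very general for the new family.

**Lemma 2.4:** *After shrinking $C$, the category $\mathrm{Perf}(\mathcal A)$ is smooth and proper over $C$. The variety $Z$ is normal and Gorenstein, with $K_Z$ numerically equivalent to $kH$. The algebra $\mathcal B$ is maximal Cohen–Macaulay, locally of finite global dimension, and Azumaya over the smooth locus of $Z$.*

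**Proof:** Étale locally, $\mathcal A_0$ is Morita equivalent to a twisted crossed product of a smooth commutative algebra. Hence it has finite projective dimension as a bimodule. By flatness, $\mathcal A$ has finite projective dimension over $\mathcal A\boxtimes_C\mathcal A^{op}$ at every point over $0$. This condition is open and $\mathfrak X$ is proper over $C$, so it holds everywhere after shrinking $C$. This gives smoothness and finite global dimension. Properness follows from coherence.

The normal, Gorenstein and Cohen–Macaulay properties pass to nearby fibers, as do connectedness and numerical triviality of $K-kH$. So does the property of being Azumaya outside codimension two. On the smooth locus $\mathcal B$ is locally free. There $\mathcal B\otimes\mathcal B^{op}\to\mathcal End(\mathcal B)$ is an isomorphism in codimension one, hence an isomorphism. $\Box$

Write $HH_*(\mathcal B)$ for the Hochschild homology of $\mathrm{Perf}(\mathcal B)$. Let $T$ be the automorphism induced by tensoring with $\mathcal O(1)$.

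**Proposition 2.5:** *We have*
$$\dim HH_j(\mathcal B)=\sum_{p-q=j}\dim H^{p,q}_{orb}(X,\mathcal L_\alpha).$$
*The rank of $T-1$ on $HH_*(\mathcal B)$ equals the rank of $H$ on $H^*_{orb}(X,\mathcal L_\alpha)$.*

**Proof:** The multiplicative Hochschild–Kostant–Rosenberg theorem [FPSS] identifies the Hochschild and periodic cyclic homology of a smooth Deligne–Mumford stack with the Hodge and de Rham cohomology of its inertia stack. Apply it to the $\mu_r$-gerbe of $\alpha$ and take the summand of weight one, as in [BP]. It identifies both $HH_*(\mathcal A_0)$ and $HP_*(\mathcal A_0)$ with $H^*_{orb}(X,\mathcal L_\alpha)$, with $T$ acting as $e^H$.

We use Kaledin's degeneration theorem in its relative form [M]. It says that $HH_j$ and $HP_j$ of a smooth and proper category over $C$ are vector bundles compatible with base change, and that on each fiber $HH_*$ is the associated graded of $HP_*$. This proves the first assertion.

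The operator $T$ is horizontal for Getzler's Gauss–Manin connection on $HP_*$ (see [PVV]). Writing $\mathrm{rk}$ for the rank of $T-1$, we obtain
$$\mathrm{rk}_{HH(\mathcal B)}\le \mathrm{rk}_{HP(\mathcal B)}=\mathrm{rk}_{HP(\mathcal A_0)}=\mathrm{rk}_{HH(\mathcal A_0)}\le \mathrm{rk}_{HH(\mathcal B)}.$$
The first inequality comes from passing to the associated graded, and the last from semicontinuity. $\Box$

## 3. Euler forms and intersection cohomology

We call $Z$ *locally small* if some étale cover $U\to Z$ has a projective small resolution $Y\to U$. Conifold singularities have this property. By Bertini's theorem, both being locally small and having conifold singularities pass to general hypersurface sections.

### 3.1 Local Euler forms

**Definition 3.1:** *Let $\eta$ be a scheme point of $Z$ other than the generic point, and put $\Lambda=\mathcal B\otimes\mathcal O^{sh}_{Z,\eta}$. The* Euler form *at $\eta$ pairs a right module $b$ and a left module $a$ of finite length by*
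$$\langle b,a\rangle=\sum_i(-1)^i\,\mathrm{length}\ \mathrm{Tor}^\Lambda_i(b,a).$$

**Lemma 3.2:** *Suppose that the Euler form is nonzero at a nonclosed point $\eta$. Then for a general hypersurface, some Euler form of $\mathcal B|_{D_t}$ is nonzero.*

**Proof:** Spread out modules with $\langle b,a\rangle\ne0$ to an étale neighborhood of $\eta$, with support on an irreducible subvariety $V$ of positive dimension. A general $D_t$ meets $V$, and its equation $f$ is a nonzerodivisor on $\mathcal B$, on $a$ and $b$, and on all their Tor sheaves. Then
$$\mathrm{Tor}^{\mathcal B/f}_i(b/f,a/f)=\mathrm{Tor}^{\mathcal B}_i(b,a)/f.$$
At a generic point of $V\cap D_t$, the alternating sum of lengths is a positive multiple of $\langle b,a\rangle$. $\Box$

**Lemma 3.3:** *The Euler form vanishes at a closed point where $Z$ is smooth or has a conifold singularity.*

**Proof:** Let $R$ be the completed local ring and $\Lambda=\mathcal B\otimes R$. It suffices to show that each simple module $S$ has class zero in $K_0(\Lambda)$. If $\Lambda$ has only one simple module, then $K_0(\Lambda)=\mathbb Z$ is detected by the rank over $R$, and we are done. This covers smooth points.

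At a conifold point, cut $R$ by a regular sequence of length $n-2\ge1$ to get $R'=\mathbb C[[x,y]]^{\mathbb Z_2}$. The algebra $\Lambda'=\Lambda\otimes_RR'$ is reflexive, and is Azumaya off the closed point. Its reflexive pull-back to $\mathbb C[[x,y]]$ is therefore an equivariant Azumaya algebra. Since $H^2(\mathbb Z_2,\mathbb C^*)=0$, we get
$$\Lambda'\cong(\mathrm{End}(V)\otimes\mathbb C[[x,y]])^{\mathbb Z_2}$$
for a representation $V$ of $\mathbb Z_2$.

If $V$ contains only one character, then $\Lambda'$, and hence $\Lambda$, has one simple module. Otherwise $\Lambda'$ is Morita equivalent to the crossed product, which has finite global dimension. In that case the isomorphism $K_0(\Lambda)\to K_0(\Lambda')$ sends $[S]$ to
$$[S\otimes^L_RR']=\sum_i(-1)^i\binom{n-2}{i}[S]=0.\qquad\Box$$

### 3.2 Correspondences

Let $U$ be a connected variety étale over $Z$. Consider pairs $(V,\mathcal C)$ of two kinds: $(U,\mathcal B|_U)$, and $(V,\mathcal O_V)$ for a projective resolution $f:V\to U$. A *correspondence* from $(V,\mathcal C)$ to $(V',\mathcal C')$ is an element of the rational Grothendieck group of coherent $(\mathcal C',\mathcal C)$-bimodules on $V'\times_UV$. Correspondences compose by convolution of Fourier–Mukai kernels, because all the algebras have finite global dimension. We use three standard properties.

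1. Composition commutes with étale base change. Define the *rank* of a correspondence as its dimension at the generic point, divided by the degrees of the two central simple algebras there. Rank is multiplicative. Any two objects are joined by a correspondence of rank one, namely a multiple of the pull-back of $\mathcal B$.
2. For $U=Z$, correspondences act functorially on Hochschild homology and commute with $T$.
3. A correspondence between resolutions gives, through its Chern character and the Todd class, a finite sum of morphisms $Rf_*\mathbb Q_V\to Rf'_*\mathbb Q_{V'}[2j]$. This respects composition and étale base change [CG, §§5.11, 8.6]. For $U=Z$, the induced map on cohomology agrees with the action in (2) under the Hochschild–Kostant–Rosenberg isomorphism [MS].

**Theorem 3.4:** *Suppose that $Z$ is locally small and that the Euler forms vanish at all nonclosed points. Then the sum $N$ of their ranks at closed points is finite, and*
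$$HH_*(\mathcal B)\cong IH^*(Z,\mathbb C)\oplus\mathbb C^N.$$
*Here $IH^{p,q}$ lies in degree $p-q$ and $\mathbb C^N$ in degree zero. The operator $T$ acts as $e^H$ on the first summand and as the identity on the second.*

**Proof:** *Step 1: removing the points.* At each closed point choose rational classes $a_i,b_i$ which are dual bases modulo the kernels of the Euler form. The bimodule classes $a_i\boxtimes b_i$ are orthogonal idempotent correspondences of $\mathcal B$. Each factors through $\mathrm{Perf}(\mathbb C)$, and splits off a line in $HH_0(\mathcal B)$ fixed by $T$. Thus $N$ is finite. Put
$$\varepsilon=1-\sum a_i\boxtimes b_i.$$
It remains to identify $\varepsilon HH_*(\mathcal B)$.

*Step 2: over every $U$, the summand $(\mathcal B,\varepsilon)$ is a retract of every resolution.* Let $\mathcal R$ be the ring of self-correspondences of $\mathcal B|_U$. Let $\mathcal R_d$ be the ideal spanned by bimodules with support of dimension $\le d$. The ideal of rank zero is $\mathcal R_{n-1}$.

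We claim that $\mathcal R_d^2\subset\mathcal R_{d-1}$ for $1\le d<n$. By the localization sequence, it is enough to check that a product has zero finite-length class at each $d$-dimensional point $\eta$. This can be checked after strict henselization. There the simple bimodules have the form $a\boxtimes b$, and
$$(a\boxtimes b)(a'\boxtimes b')=\langle b,a'\rangle\,a\boxtimes b'=0.$$
At a closed point, $\varepsilon a'$ lies in the kernel of the Euler form. The same formula therefore gives $(\varepsilon\mathcal R_0\varepsilon)^2=0$. Hence $\varepsilon\mathcal R_{n-1}\varepsilon$ is nilpotent, and every element of rank one in $\varepsilon\mathcal R\varepsilon$ is invertible.

For a resolution $V\to U$, choose correspondences $F:V\to\mathcal B$ and $G:\mathcal B\to V$ of rank one. Then $\varepsilon FG\varepsilon$ is invertible, which gives the retraction.

*Step 3: comparison with $IC$.* Apply Step 2 to a resolution $f:W\to Z$. We obtain an idempotent self-correspondence $e$ of $W$, of rank one, with $(W,e)\cong(\mathcal B,\varepsilon)$.

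Normalize the intersection complex $IC$ to be $\mathbb Q$ on the smooth locus. By the decomposition theorem it is a summand of $Rf_*\mathbb Q_W$, compatibly with Hodge structures [S]. Let $i$ and $\rho$ be the inclusion and the projection. The composite $\rho ei$ is a sum of morphisms $IC\to IC[2j]$. These vanish for $j<0$, and the term $j=0$ is the identity because $e$ has rank one. So $\rho ei$ is invertible. The endomorphism
$$e'=ei(\rho ei)^{-1}\rho e$$
of $\bigoplus_jRf_*\mathbb Q_W[2j]$ is an idempotent with $ee'=e'e=e'$. Its image is isomorphic to $\bigoplus_jIC[2j]$.

Let $x\in Z$ be a closed point, and let $Y\to U$ be a small resolution of an étale neighborhood. By Step 2, $e|_U$ factors through $Y$. So the dimension of the image of $e$ on the stalk $H^*(W_x)$ is at most
$$\dim H^*(Y_x)=\dim H^*(IC_x).$$
This is the dimension of the image of $e'$ on that stalk. The idempotent $e-e'$ therefore vanishes on all stalks, and so is zero.

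Consequently $ei$ maps $IH^*(Z)$ isomorphically onto $eH^*(W)\cong\varepsilon HH_*(\mathcal B)$. This map preserves $p-q$ and commutes with $T$. $\Box$

## 4. Modular invariance and the Libgober–Wood identity

For Hodge numbers $h^{p,q}$ in dimension $n$, put
$$\chi(z)=\sum(-1)^{p+q}h^{p,q}e^{(p-n/2)z}.$$
Write $\chi_\alpha(X;z)$ and $\chi_{IH}(Z;z)$ for the functions attached to twisted orbifold cohomology and to intersection cohomology. Throughout this section $Z$ is locally small, so it has canonical singularities.

### 4.1 Local small resolutions

Let $f:W\to Z$ be a log resolution, with $K_W=f^*K_Z+\sum(\nu_i-1)E_i$. Let $E_I^\circ$ be the set of points lying on exactly the divisors indexed by $I$. Batyrev's stringy $E$-function [Ba1] gives
$$\chi_{st}(Z;z)=e^{-nz/2}\sum_IE(E_I^\circ;e^z,1)\prod_{i\in I}\frac{e^z-1}{e^{\nu_iz}-1}.\tag{4.1}$$
Local small resolutions need not glue, so the following requires an argument.

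**Lemma 4.1:** $\chi_{IH}(Z;z)=\chi_{st}(Z;z)$.

**Proof:** Let $u:U\to Z$ be an étale surjection with $U$ affine, and $g:Y\to U$ a small resolution. Work in the Grothendieck group of mixed Hodge modules. Put $\mathbb L=[\mathbb Q(-1)]$ and invert the elements $1+\mathbb L+\dots+\mathbb L^j$. Define
$$St=\sum_I[Rf_!\mathbb Q_{E_I^\circ}]\prod_{i\in I}\frac{\mathbb L-1}{\mathbb L^{\nu_i}-1}.$$
The relative stringy class is independent of the resolution (see [BSY, §3]). Since $g$ is small, hence crepant,
$$u^*St=[Rg_*\mathbb Q_Y]=u^*[IC].$$
For a class $\xi$ on $Z$ put $\chi_y(\xi)=\sum(-1)^jy^p\dim\mathrm{gr}_F^pH^j(Z,\xi)$. After clearing denominators, it is enough to show that $u^*\xi=0$ implies $\chi_y(\xi)=0$.

Let $d$ bound the cardinality of the fibers of $u$, and put
$$\theta=\prod_{m=1}^d\big(m-[u_!\mathbb Q_U]\big).$$
If $u^*\xi=0$, the projection formula gives $\xi\theta=d!\,\xi$. We show that $\chi_y(\xi\theta)=0$ for every class $\xi$.

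By additivity, take $\xi=j_!\mathcal H$. Here $j:S\to Z$ is a smooth connected locally closed subvariety over which $u$ is finite, and $\mathcal H$ is a polarizable variation of Hodge structure. Choose a Galois étale cover $S'\to S$, with group $\Gamma$, which splits $U|_S$. Choose also a smooth projective equivariant compactification $\overline{S'}$ mapping to $Z$. For $\sigma\in\Gamma$, let $m(\sigma)$ be the number of sheets of $U|_S$ fixed by $\sigma$. Then
$$\chi_y(\xi\theta)=\frac1{|\Gamma|}\sum_{\sigma}\ \prod_{m=1}^d(m-m(\sigma))\ \sum_{j,p}(-1)^jy^p\,\mathrm{tr}\big(\sigma\mid\mathrm{gr}^p_FH^j_c(S',\mathcal H)\big).$$

Suppose that $\sigma$ fixes a point of $\overline{S'}$. Near its image in $Z$, the map $u$ has an analytic section. A small invariant neighborhood of the fixed point meets $S'$ in a connected set, over which this section selects a $\sigma$-invariant sheet. So $1\le m(\sigma)\le d$, and the product vanishes.

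Suppose that $\sigma$ has no fixed point. By Saito's strictness theorem, $\mathrm{gr}_F^pH^*_c(S',\mathcal H)$ is the hypercohomology of an equivariant bounded coherent complex on $\overline{S'}$, the graded de Rham complex. The alternating trace then vanishes by the holomorphic Lefschetz theorem. $\Box$

### 4.2 The identity

Put $s(w)=2\sinh(w/2)$. Consider a component of the stack of points of $\mathcal X$ equipped with a pair $(g,h)$ of commuting automorphisms. Over it, $T\mathcal X$ splits into eigenbundles on which $g,h$ act by $e^{2\pi ia},e^{2\pi ib}$, with $0\le a,b<1$. Letting $x$ run through their Chern roots, define
$$\Theta_\alpha=\gamma(g,h)\prod_{a=b=0}\frac{x\,s(x-z)}{s(x)}\prod_{a=0\ne b}\frac{s(x+2\pi ib-z)}{s(x+2\pi ib)}\prod_{a\ne0}e^{(a-1/2)z}.$$
Apply the Kawasaki–Riemann–Roch theorem [T] to the bundles $\Omega^p\otimes L_{(g)}$ on the sectors. It gives $\chi_\alpha(X;z)=\int\Theta_\alpha$, summed over all components.

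On $W$, with $x$ running through the Chern roots of $TW$, define
$$\Theta_{st}=\prod\frac{x\,s(x-z)}{s(x)}\prod_i\frac{s(E_i-\nu_iz)\,s(z)}{s(E_i-z)\,s(\nu_iz)}.$$
The factor belonging to $E_i$ equals
$$1+e^{-z/2}\left(\frac{e^z-1}{e^{\nu_iz}-1}-1\right)\frac{s(E_i)}{s(E_i-z)}.$$
So Riemann–Roch on the intersections of the $E_i$ turns (4.1) into $\chi_{st}(Z;z)=\int_W\Theta_{st}$.

In both cases, adjunction shows that the function $\chi$ of a general hypersurface section of degree $m$ is
$$\int\Theta\cdot\frac{s(mH)}{s(mH-z)}.\tag{4.2}$$

**Lemma 4.2:** *For $\Theta=\Theta_\alpha$ and for $\Theta=\Theta_{st}$, the coefficient of $z^2$ in*
$$\int\Theta\cdot\exp\left(-\frac{kHz}{12}-\frac{nz^2}{24}\right)\tag{4.3}$$
*is zero.*

**Proof:** Take a lattice with oriented basis $\omega_1,\omega_2$. Let $\sigma$ be its Weierstrass function, and $\eta$ the $\mathbb R$-linear extension of its quasi-period map. The function
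$$\phi_\xi(x,z)=e^{\eta(\xi)z}\,\frac{\sigma(x+\xi-z)}{\sigma(x+\xi)}$$
depends only on $\xi$ modulo the lattice. In the orbifold case put
$$\Phi(z)=\int\gamma(g,h)\prod_{a=b=0}x\,\phi_0(x,z)\prod_{(a,b)\ne(0,0)}\phi_{b\omega_1-a\omega_2}(x,z).$$
A change of oriented basis amounts to replacing $(g,h)$ by its transform under an element of $SL(2,\mathbb Z)$. This permutes the components of the stack of commuting pairs, and it preserves $\gamma(g,h)$. Thus $\Phi$ depends only on the lattice. In the stringy case, define $\Phi$ by replacing $s$ with $\sigma$ in $\int\Theta_{st}$.

In both cases $\Phi$ is unchanged when $z$ and the lattice are rescaled together, as one sees by rescaling the cohomology classes too. Its $z^2$-coefficient is therefore a holomorphic function of the lattice of weight two.

Now take $\omega_1=2\pi i$, $\omega_2=2\pi i\tau$ and $q=e^{2\pi i\tau}$. Then $\sigma(w)=e^{cw^2}\vartheta(w)$, where
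$$\vartheta(w)=s(w)\prod_{j\ge1}\frac{(1-q^je^w)(1-q^je^{-w})}{(1-q^j)^2},$$
and $c\to-1/24$ as $q\to0$. For $\xi=b\omega_1-a\omega_2$, Legendre's relation gives
$$\phi_\xi(x,z)=e^{c(z^2-2xz)}\,e^{az}\,\frac{\vartheta(x+\xi-z)}{\vartheta(x+\xi)}.$$
The last quotient tends to $e^{-z/2}$ if $0<a<1$, and to the corresponding quotient of the functions $s$ if $a=0$. The product of the first factors tends to $\exp(c_1z/12-nz^2/24)$.

In the stringy case, $E_i$ contributes the further factor $\exp((\nu_i-1)E_iz/12)$. These factors change $c_1(W)$ into $-f^*K_Z$. So in both cases $\Phi$ tends to (4.3).

The $z^2$-coefficient of $\Phi$ is thus a modular form of weight two for $SL(2,\mathbb Z)$, and hence is zero. $\Box$

**Proposition 4.3:** *Suppose that $\chi_\alpha(D;z)=\chi_{IH}(D_t;z)$ for general hypersurfaces of every degree. Then $\delta(z)=\chi_\alpha(X;z)-\chi_{IH}(Z;z)$ satisfies*
$$\delta''(0)=\frac n{12}\,\delta(0).$$

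**Proof:** By Lemma 4.1 we may replace $\chi_{IH}$ by $\chi_{st}$, for $Z$ and for its sections. Write
$$\frac{s(x)}{s(x-z)}=\sum_{j\ge1}\psi_j(z)x^j.$$
Each $\psi_j$ is nonzero, since it has a pole of order $j$ at $z=0$. Comparing powers of $m$ in (4.2) gives $\int\Theta_\alpha H^j=\int\Theta_{st}H^j$ for all $j\ge1$. The difference of the two expressions (4.3) is therefore $\delta(z)e^{-nz^2/24}$. Its $z^2$-coefficient vanishes by Lemma 4.2. $\Box$

## 5. Proof of the main theorem

Assume (2.1), together with (a) or (b). We prove the following statements simultaneously, by induction on $n$.

1. All regular sectors of $X$ are balanced.
2. All Euler forms of $\mathcal B$ vanish.
3. The equality (1.1) holds.

If $n=1$, then $X$ and $Z$ are smooth curves of the same genus, there are no twisted sectors, and $\mathcal B$ is Azumaya. All three statements follow.

Let $n\ge2$. The hypotheses pass to general hypersurface sections, so the three statements hold for them. Every sector of positive dimension meets such a section. Hence the regular unbalanced sectors of $X$ form a finite set $\Sigma$ of zero-dimensional sectors. Each contributes one class, of type $(\iota_{(g)},\iota_{(g)})$, which is annihilated by $H$.

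By Lemma 3.2, the Euler forms of $\mathcal B$ vanish at nonclosed points. So Theorem 3.4 applies; let $N$ be as there.

Let $d^{p,q}$ be the contribution of the balanced sectors to $\dim H^{p,q}_{orb}(X,\mathcal L_\alpha)$, minus $\dim IH^{p,q}(Z)$. Lemma 2.2 and the induction hypothesis give
$$d^{p,q}=d^{n-q,n-p},\qquad d^{p,q}=0\quad\text{if }|p+q-n|\ge2.\tag{5.1}$$
Comparing dimensions in Proposition 2.5 and Theorem 3.4, we get
$$\sum_{p-q=j}d^{p,q}=0\quad(j\ne0),\qquad \sum_pd^{p,p}=N-|\Sigma|.\tag{5.2}$$
By (5.1), each of these sums consists of one term of degree $n$, or of two equal terms of degrees $n\pm1$. Hence $d^{p,q}=0$ for $p\ne q$.

Consider a graded space with Betti numbers $b_j$ which satisfies hard Lefschetz centered at $n$. On it, $H$ has rank $b_{n-1}+2\sum_{j\le n-2}b_j$. The equality of ranks in Proposition 2.5 therefore gives $\sum_{p+q=n-1}d^{p,q}=0$.

It follows that the only possibly nonzero difference is $d^{n/2,n/2}=N-|\Sigma|$. When $n$ is odd there is no such term, and $N=|\Sigma|$. In either case
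$$\delta(z)=N-|\Sigma|+\sum_{(g)\in\Sigma}e^{(\iota_{(g)}-n/2)z}.$$
Thus $\delta(0)=N$, and Proposition 4.3 becomes
$$\sum_{(g)\in\Sigma}\left(\iota_{(g)}-\frac n2\right)^2=\frac n{12}\,N.$$

In case (a), $N=0$ by Lemma 3.3. Every term on the left is positive, so $\Sigma$ is empty. In case (b), $\Sigma$ is empty by assumption, so $N=0$. In both cases statements (1) and (2) hold, and all the $d^{p,q}$ vanish. This completes the induction.

Finally, the cohomology of a small resolution of $Z$ is $IH^*(Z)$ as a Hodge structure. $\Box$

**Remark 5.1:** Putting $z=0$ in Lemma 4.1 shows that the stringy Euler number of $Z$ is the Euler characteristic of $HP_*(\mathcal B)$. This is the equality of [V, Conjecture 5.3] for the algebras in Theorem 1.1. No derived equivalence with a resolution was used.

## 6. Examples

The following Clifford algebra construction is standard; compare [CGW] and [KKSS].

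Let $P$ be a product of projective spaces, of dimension $n$. Let $J_1,\dots,J_r$ be nontrivial globally generated line bundles with product $\omega_P^{-1}$, where $r\ge2$. For general sections $f_i$ of $J_i^2$, the equations $y_i^2=f_i$ define a smooth variety $M$ with trivial canonical bundle. The group $G=\mathbb Z_2^{r-1}$ of even sign changes has quotient
$$X=\{w^2=f_1\cdots f_r\}.$$
Write $g_I\in G$ for the element changing the signs in an even subset $I$. The spin representation $S$ of $SO(r)$ defines a discrete torsion $\alpha$, with phase $\gamma(g_I,g_{I'})=(-1)^{|I\cap I'|}$. It is nontrivial for $r\ge3$.

Let $Q_t$ be a pencil of symmetric matrices with entries in $H^0(J_i\otimes J_j)$, joining $Q_0=\mathrm{diag}(f_i)$ to a general matrix. Put
$$X_t=\{w^2=\det Q_t\}.$$
Let $\mathcal A$ be the Clifford algebra of $Q_t$ on $\bigoplus J_i^{-1}$. If $r$ is even, adjoin an involution anticommuting with the generators. The volume element, multiplied by this involution when $r$ is even, is central and gives $w$ after scaling. So $\mathcal A$ is an algebra on the total space, flat over the $t$-line.

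At $t=0$, send the $i$-th generator to $y_i$ times the $i$-th gamma matrix. This identifies $\mathcal A_0$ with $(\mathcal O_M\otimes\mathrm{End}\,S)^G$. The twisted group algebra of $G$ is the even complex Clifford algebra, which acts faithfully on $S$. So $S$ contains all $\alpha$-projective irreducible representations of each local group, and we have an $\alpha$-deformation.

For general $t$, the matrix $Q_t$ is transverse to the rank stratification. Corank two gives conifold singularities, and corank three occurs in codimension six.

**Example 6.1 $T^{2n}/\mathbb Z_2^{n-1}$:** Take $P=(\mathbb P^1)^n$, $r=n$, and let $J_i$ be $\mathcal O(2)$ on the $i$-th factor. Then $M$ is a product of elliptic curves. The fixed locus of $g_I$ consists of $4^{|I|}$ copies of the product of the remaining curves. For $I\ne\emptyset$, the phase selects the classes which are odd on each remaining curve. Hence the twisted Hodge polynomial $\sum h^{p,q}u^pv^q$ is
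$$(1+uv)^n+\sum_{j\ge0}\binom n{2j}(16uv)^j(u+v)^{n-2j}.$$
For $n\le5$, Theorem 1.1(a) identifies it with the intersection Hodge polynomial of $X_t$. For $n=3$ we recover $(h^{1,1},h^{2,1})=(3,51)$. For $n=4$ we get
$$(h^{1,1},h^{2,1},h^{3,1},h^{2,2})=(4,0,100,460),$$
and for $n=5$,
$$(h^{1,1},h^{2,2},h^{4,1},h^{3,2})=(5,10,165,1770).$$

**Example 6.2 Nontrivial discrete torsion in every dimension:** Take $P=\mathbb P^1\times\mathbb P^1\times\mathbb P^m$ and $r=3$, with the $J_i$ the anticanonical bundles of the factors. Then $X=(E_1\times E_2\times M')/\mathbb Z_2^2$. Here $E_1,E_2$ are elliptic curves, and $M'$ is the double cover of $\mathbb P^m$ branched along a smooth hypersurface $B$ of degree $2m+2$.

The entries $Q_{11},Q_{12},Q_{22}$ are three general sections on $\mathbb P^1\times\mathbb P^1$, so they have no common zero. Thus corank three never occurs, and Theorem 1.1(a) applies for all $m$. Let $h_B$ be the Hodge polynomial of $B$, and $h^-$ that of the anti-invariant cohomology of $M'$. The intersection Hodge polynomial of $X_t$ is
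$$(1+uv)^2\sum_{j=0}^m(uv)^j+\big((u+v)^2+16uv\big)h^-+8uv(u+v)\,h_B.$$

**Example 6.3 Beyond conifold singularities:** Divide $\{1,\dots,r\}$ into blocks. Let $G$ consist of the sign changes which are even on each block, and take $Q_t$ block diagonal. The fiber product of the double covers, with the tensor product of the algebras above, is again an $\alpha$-deformation.

Suppose that no block attains corank three; blocks of size two, or of the kind in Example 6.2, will do. Then the singularities of $X_t$ are locally products of several conifolds, so $X_t$ is locally small. Every element of $G$ is its own inverse, so the hard Lefschetz condition holds and Theorem 1.1(b) applies.
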